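# Gromov–Witten invariants from the Fukaya category, and mirror symmetry for the quintic in all genera

Claude

*Autonomous unpublished manuscript*

**Abstract.** Costello attached enumerative invariants of every genus to a smooth and proper Calabi–Yau $A_\infty$ category with a splitting of its Hodge filtration. For a Fukaya category they are conjectured to be the Gromov–Witten invariants. We prove this for monotone Lagrangians in monotone symplectic manifolds, and for Lagrangian spheres in projective Calabi–Yau manifolds, whenever the category is smooth and its Hochschild homology has the expected dimension. As an application, the Gromov–Witten invariants of a Calabi–Yau hypersurface of dimension at least three in projective space equal, in every genus, the categorical invariants of its mirror. This includes the quintic threefold.

**Contents**

1. Introduction
2. Categorical enumerative invariants
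3. The field theory of a symplectic manifold
4. The comparison theorem
5. Applications to mirror symmetry
6. Appendix A
7. Appendix B

## 1 Introduction

Kontsevich expected homological mirror symmetry to explain the enumerative predictions of mirror symmetry [Ko95]. For this, the Gromov–Witten invariants of a symplectic manifold must be recovered from its Fukaya category. In genus zero one uses Barannikov's semi-infinite Hodge structures [Ba01], realized on negative cyclic homology, together with a splitting of the Hodge filtration. Such splittings are studied in [AT19], and their behaviour under tensor products in [Az26]. Ganatra, Perutz and Sheridan deduced genus zero mirror symmetry from homological mirror symmetry in this way [GPS15, GS25].

In higher genus, Costello associated a partition function to a Calabi–Yau category with a splitting [Co07, Co09]. Căldăraru and Tu expressed its coefficients, the *categorical enumerative invariants*, as finite sums over graphs [CT24]. The central conjecture is that for a Fukaya category they are the Gromov–Witten invariants; see [AT22] and [CT24, Section 1]. Previously verified cases include a point [Tu21] and the genus one, one-point invariant of an elliptic curve [CT20].

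We study this conjecture in two settings. In both, $X$ has real dimension $2d$, and $A$ is a full subcategory of a Fukaya category with finitely many objects.

**(M)** $X$ is a closed monotone symplectic manifold. The objects are closed, oriented, spin, monotone Lagrangians with rank one local systems. The category is the monotone Fukaya category [Sh16] over the Novikov field $\mathbb K$.

**(CY)** $X$ is a smooth projective variety with trivial canonical bundle and $d\ge3$. We fix a simple normal crossings divisor $D$ with ample components, and a Kähler form dual to $D$. The objects are graded Lagrangian spheres in $X\setminus D$. The category is the relative Fukaya category [Sh15, PS23] over $\mathbb K=\mathbb C((q))$, where a curve $f$ has weight $q^{f\cdot D}$.

Let $\mathcal{OC}$ be the cyclic open-closed map. We prove the following.

**Theorem 1 [= Theorem 4.4].** *In either setting, suppose that $A$ is homologically smooth and that $\dim HH_*(A)=\dim H^*(X)$.*

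*(a) The map $\mathcal{OC}:HC^-_*(A)[d]\to H^*(X;\mathbb K)[[u]]$ is an isomorphism. Its inverse restricts to a splitting $s$ of the Hodge filtration, and $\int_X\mathcal{OC}$ is a Calabi–Yau structure on $A$.*

*(b) For all $g\ge0$ and $n\geq1$ with $2g-2+n>0$, all $k_j\ge0$ and all $\alpha_j\in HH_*(A)$,*

$$\langle\tau_{k_1}\alpha_1,\dots,\tau_{k_n}\alpha_n\rangle^{A,s}_g=\langle\tau_{k_1}\mathcal{OC}(\alpha_1),\dots,\tau_{k_n}\mathcal{OC}(\alpha_n)\rangle^X_g .$$

We combine this with Sheridan's proof of homological mirror symmetry. Let $X\subset\mathbb P^{m-1}$ be a smooth hypersurface of degree $m\geq5$. Its mirror is the orbifold

$$Y=\big[\{x_1\cdots x_m+z(x_1^m+\dots+x_m^m)=0\}\,/\,(\mathbb Z/m)^{m-2}\big].$$

**Theorem 2 [= Theorem 5.2].** *After the mirror map $z=z(q)$, the categorical enumerative invariants of $D^b\mathrm{Coh}(Y)$, with its canonical volume form and splitting, equal the Gromov–Witten invariants of $X$ in all genera.*

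For the quintic, the predictions of [BCOV94] were proved in genus one by Zinger [Zi09], and in genus two in [GJR17, CGL18]. The Feynman rule [CGL18] and the conifold gap [CGYZ26] hold in all genera, but in large genus they leave constants undetermined. On the mirror side, Shen and Tu proved the holomorphic anomaly equations for the categorical invariants [ST26]. Theorem 2 identifies the two sides with no ambiguity.

The strategy is due to Costello [Co07]. He showed that the closed field theory of a category maps to the closed sector of any open-closed theory extending it, and he conjectured that holomorphic curves provide such a theory. Hirschi and Hugtenburg pursue this for general $X$ by virtual methods [HH25]. We construct the theory in our two settings by classical transversality, and we compute its partition function.

There are three difficulties.

- *Degenerating domains.* We use only compact families of surfaces with prescribed necks. No boundary circle can shrink to a point, and every component carries a Hamiltonian perturbation. The use of cubes of Floer data follows [AGV24].
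- *The circle action.* We take $H^*(X)$ itself as the closed state space, and factor a node through a chain joining the diagonal to its Künneth decomposition. Such propagators are familiar from Chern–Simons perturbation theory. The circle then acts by zero at the chain level.
- *Disc bubbling in (CY).* By an argument of Welschinger [We08], a Lagrangian sphere bounds no holomorphic discs below any given area, for a suitable almost complex structure. We pass to the limit with an ultrapower of the coefficient field.

We do not treat general symplectic manifolds or obstructed Lagrangians.

### 1.1 Notation and conventions

Complexes are $\mathbb Z/2$-graded in (M) and $\mathbb Z$-graded in (CY). Gromov–Witten invariants are ancestor invariants, so the classes $\psi_j$ come from $\overline M_{g,n}$. We use the definition of Ruan and Tian [RT97]. It agrees with the virtual and algebraic definitions [Hi23, LT99]. The signs of $u$ and of the genus parameter are chosen so that $u_j$ corresponds to $\psi_j$ and spaces of closed curves have their complex orientations.

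*Chains* are alternating cubical chains. They are spanned by smooth maps from, or families over, the cubes $[0,1]^k$, modulo $\sigma\circ h=\mathrm{sgn}(h)\sigma$ for every symmetry $h$ of the cube. They compute rational homology, and their product is strictly associative and graded commutative. A cube independent of one coordinate is zero; we call it *degenerate*.

We quote from [MS12, Se08, RT97] the usual Gromov–Floer compactness theorem, the gluing of regular solutions at chords and interior nodes, and transversality for simple spheres.

## 2 Categorical enumerative invariants

### 2.1 Open-closed field theories

Fix a finite set of labels. A *surface* is a compact Riemann surface, possibly disconnected and with boundary, with interior marked points and boundary punctures. Each marked point has a parametrized holomorphic disc and each puncture has a strip-like end, all pairwise disjoint. Marked points are *closed* inputs or outputs, and punctures are *open* inputs or outputs. The components of the punctured boundary are labelled. Components without boundary must be stable.

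We also allow *thin cylinders*, whose only modulus is an angle. One kind has a closed input and a closed output, and sewing it rotates a disc. The other kind has two closed inputs, and sewing it joins two outputs.

Nothing can be sewn to a component without inputs or outputs, and such components do not enter the invariants below. We omit them, together with the compositions that would create them. The remaining surfaces have no automorphisms.

Let $\mathcal S$ be the symmetric monoidal dg category of chains of surfaces, composed by sewing. The coefficients are the $d$-th power of the line $\det H^*(\Sigma;\mathbb R)$, with the correction at open outputs used in [Co07]. On components without boundary, the complex orientation trivializes this line.

A *field theory* is a symmetric monoidal dg functor $Z$ to complexes, defined on $\mathcal S$ or on a quasi-equivalent category. Strips are units up to homotopy, and must act by quasi-isomorphisms. The closed state space $V$ of $Z$ has a circle operator $B$ and a pairing, given by the two kinds of thin cylinder.

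**Theorem 2.1 (Costello [Co07, Theorem A]; see also [WW16]).** *The open sector of a field theory is a Calabi–Yau $A_\infty$ category $A$ of dimension $d$. Discs with one closed output define, up to homotopy, a morphism*

$$C_*(A)[d]\longrightarrow V$$

*of algebras over the surfaces without boundary that have an input on each component. On Hochschild chains these surfaces act by the ribbon graph formulas. In particular, the circle acts by Connes' operator and the pairing is the Mukai pairing.*

This morphism is the counit from Costello's universal extension of the open sector. That extension is built from surfaces with boundary on every component, so it is unaffected by our omission of the sphere with one input.

### 2.2 String vertices and splittings

Let $M^{\mathrm{fr}}_{g,n}$ be the space of connected surfaces without boundary, of genus $g$ and with $n\geq1$ outputs. Consider the equivariant chain complexes

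$$C_*(M^{\mathrm{fr}}_{g,n})[u_1^{-1},\dots,u_n^{-1}]_{S_n},\qquad \partial_{\rm eq}=\partial+\sum_j u_jB_j .$$

Sewing two outputs with a full twist defines an operator $\Delta$ and a bracket. The *string vertices* $\mathcal V=\sum\hbar^g\mathcal V_{g,n}$ solve the master equation

$$\partial_{\rm eq}\mathcal V+\hbar\Delta\mathcal V+\tfrac12\{\mathcal V,\mathcal V\}=0,\qquad \mathcal V_{0,3}=\tfrac1{3!}[\mathrm{pt}].\tag{1}$$

They exist and are unique up to homotopy, and $\mathcal V_{g,n}$ has degree $6g-6+2n$ [Co09].

Let $A$ be smooth, proper and Calabi–Yau. A *splitting* is a section $s:HH_*(A)\to HC^-_*(A)$ that carries the Mukai pairing to the higher residue pairing. One applies the closed operations to the string vertices and uses $s$ to trivialize the circle action. The result is a collection of tensors

$$F^{A,s}_{g,n}\in\mathrm{Sym}^n\big(HH_*(A)[d][u^{-1}]\big).$$

Their coefficients are the invariants $\langle\tau_{k_1}\alpha_1,\dots,\tau_{k_n}\alpha_n\rangle_g^{A,s}$. We need two properties of the construction [Co09, CT24, AT22].

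**(I1)** It applies to any algebra $V$ over the closed operations of Theorem 2.1, equipped with a splitting. The result is invariant under quasi-isomorphisms and commutes with extension of the ground field. For categories it is Morita invariant.

**(I2)** Suppose that $V$ is the closed sector of a field theory $Z$, so that stable surfaces without inputs also act. Suppose that the differential and $B$ vanish on $V$, and use the tautological splitting. Then $F_{g,n}=Z(\mathcal V_{g,n})$.

For (I2), recall that [CT24] replaces $\mathcal V$ by its image under a Koszul resolution map, which turns an output into an input using the pairing. If surfaces without inputs act, this map commutes with $Z$, and the resolution can be omitted. The remaining step, the trivialization of the circle action, is the identity under the stated hypotheses.

## 3 The field theory of a symplectic manifold

### 3.1 State spaces

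**Lemma 3.1 (cf. [We08]).** *In setting (CY), let $L$ be a Lagrangian sphere and $i$ a positive integer. There is a compatible almost complex structure $J_{L,i}$ admitting no nonconstant disc with boundary on $L$, and no nonconstant sphere meeting $L$, of area at most $i$. It may be prescribed outside a neighbourhood of $L$.*

*Proof.* Choose a generic metric on $L$ close to the round one. Its closed geodesics are nondegenerate and have Morse index at least $d-1$. Stretch the neck along a small cosphere bundle of $L$, using an almost complex structure that is generic just outside the neck.

Suppose that such curves exist for arbitrarily long necks. They cannot stay in the exact neighbourhood of $L$. By [BEHWZ03], the limit therefore contains a genus zero curve in the completed complement with at least one negative puncture.

The underlying simple curve is regular. Let $p\geq1$ be its number of punctures. Since $c_1(X)=0$ and $L$ is simply connected, its index is

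$$(d-3)(2-p)-\sum_{j=1}^p\mathrm{ind}(\gamma_j)\ \le\ 2d-6-p(2d-4)\ \le\ -2 .$$

This is impossible. ∎

In (M), put $\Lambda=\mathbb K$ and choose a generic $J_L$ for each object.

In (CY), fix a nonprincipal ultrafilter on $\mathbb N$. Let $\widehat{\mathbb C}$ be the field of complex sequences modulo agreement on a member of the ultrafilter, and put $\Lambda=\widehat{\mathbb C}((q))$. All Floer and perturbation data will be sequences indexed by $i$, with $J_L=J_{L,i}$. A count defined for all large $i$ gives an element of $\widehat{\mathbb C}$. An identity among counts that holds for all large $i$ holds in $\widehat{\mathbb C}$. We usually suppress $i$.

Make the Lagrangians pairwise transverse. For each pair choose a Floer datum $(H,J_t)$, with $J_t$ a generic path from $J_L$ to $J_{L'}$. We take $H=0$ if $L\ne L'$. If $L=L'$ we take $H=\varepsilon h_L$, with $h_L|_L$ Morse and $\varepsilon$ small. In (CY), $h_L$ is supported near $L$ and has two critical points on $L$, and $\varepsilon$ may depend on $i$. The open state space is $CF^*(L,L';\Lambda)$. Its generators do not depend on $i$.

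The closed state space is $V=H^*(X;\Lambda)$, with zero differential. Choose rational cycles $N_a$ representing a basis, one of them the fundamental cycle. Let $\delta$ be the diagonal cycle in $X\times X$, and let $\delta'=\sum\eta^{ab}N_a\times N_b$ be its Künneth decomposition.

Both cycles are invariant under exchanging the factors. By averaging, there is an invariant chain $P_0$ with $\partial P_0=\delta'-\delta$. Put

$$P=[0,\tfrac12]\times\delta+\{\tfrac12\}\times P_0+[\tfrac12,1]\times\delta' .$$

Then

$$\partial P=\{1\}\times\delta'-\{0\}\times\delta .\tag{2}$$

### 3.2 Broken surfaces

A *broken surface* is a surface with a set of *edges*. An open edge pairs an open output with an open input having the same labels. A closed edge pairs two marked points, whose discs are taken up to opposite rotations. The components before sewing are called *pieces*.

**Definition 3.2.** A *cube of broken surfaces* is a family of broken surfaces over a base cube, with one of the following types assigned to each edge. Necks and propagators each add one coordinate to the cube.

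| Type | Edge | Added coordinate | Faces at $0$ and at $1$ |
|---|---|---|---|
| neck | open | $t$, giving length $t/(1-t)$ | sewn, broken |
| neck | closed | $t$, giving length $t/(1-t)$ | sewn, node |
| propagator | closed | $t$ | node, broken |
| node | closed | none | |
| broken | open or closed | none | |

On a sewn face the edge is erased. The *domain* over a point of the cube is obtained by inserting all necks of finite length.

These cubes span a symmetric monoidal dg category $\mathcal D$. Composition takes the product of the cubes and creates broken edges. Thin cylinders are absorbed, by rotating a disc or by creating a broken closed edge.

**Lemma 3.3.** *Sewing all edges with length zero is a quasi-equivalence $\mathcal D\to\mathcal S$.*

*Proof.* This is a dg functor, and it is left inverse to the inclusion of the subcomplex of cubes without edges. Filter $\mathcal D$ by the number of edges. A graded piece consists of the coinvariants, under a finite group, of the chains on a space of broken surfaces tensored with one complex for each edge.

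For an open edge that complex is given by $\partial(\text{neck})=\text{broken}$. For a closed edge it is given by

$$\partial(\text{neck})=\text{node},\qquad\partial(\text{propagator})=\text{broken}-\text{node}.$$

Both are acyclic. So only cubes without edges contribute to homology. ∎

### 3.3 Perturbation data

A *perturbation datum* on a cube is a smooth family of pairs $(K,J)$ on its domains. Here $K$ is a one-form with values in $C^\infty(X)$, and $J$ is a domain-dependent compatible almost complex structure. We impose the usual conditions [Se08, Section 9].

1. Along a boundary component labelled $L$, the restriction of $K$ vanishes on $L$, and $J=J_L$.
2. Far out on the ends, and on the middle part of long open necks, $(K,J)=(H\,dt,J_t)$.
3. Near marked points, and on the middle part of long closed necks, $K=0$ and $J$ is independent of the point of the domain. The values of $J$ on the two branches of a node agree.
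4. Along a face where a neck has infinite length, the datum agrees to infinite order with the one obtained by gluing.

In (CY) we require the sequence $K_i$ to be bounded in $C^\infty$, and the regions in conditions 2 and 3 to be independent of $i$. No bound is imposed on $J_i$. The data need not preserve $D$.

A *solution* is a point $b$ of the cube with a map $f$ from the domain over $b$ to $X$ satisfying

$$(df-X_K)^{0,1}_J=0 .$$

The boundary maps to the labelling Lagrangians, the ends converge to given chords, and the closed inputs and outputs map to given cycles $N_a$. At the edges we require the following.

- The two ends of a broken open edge converge to the same chord.
- For a closed edge $\{p,p'\}$, the pair $(f(p),f(p'))$ lies in $\delta$ if the edge is a node, and in $\delta'$ if it is broken.
- For a propagator with coordinate $t$, the triple $(t,f(p),f(p'))$ lies in $P$.

A constraint by a chain means the weighted sum of the fibre products with its cubes.

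**Definition 3.4.** A datum is *regular* if the following hold over every open face of the cube, including its interior.

**(R1)** All spaces of solutions are cut out transversely, for every open face of the constraining chains.

**(R2)** Consider limiting configurations of virtual dimension $v$ that consist of a pair $(b,f)$ with at least one nonconstant tree of spheres attached at an interior point. The trees may carry marked points and nodes. The pairs $(b,f)$ that occur are covered by countably many manifolds of dimension at most $v-2$.

Both conditions are preserved by faces and products. Thus cubes with regular data span a symmetric monoidal dg category $\mathcal P$.

**Lemma 3.5 (proved in Appendix A).** *Compatible regular data on the boundary of a cube extend to a regular datum on the cube.*

**Proposition 3.6.** *The forgetful functor $\pi:\mathcal P\to\mathcal D$ is a surjective quasi-isomorphism on morphism complexes.*

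*Proof.* First consider the complexes freely spanned by cubes, without the alternating relation. By Lemma 3.5 and induction on dimension, choose a regular datum $\sigma(c)$ on every cube $c$, compatibly with faces. Then $\sigma$ is a chain map and $\pi\sigma=1$.

For a cube $x$ with a regular datum, choose inductively a regular datum $h(x)$ on $[0,1]\times\pi(x)$. We prescribe it to be $x$ and $\sigma\pi(x)$ at the two ends, and $h(y)$ over each face $y$ of $x$. These prescriptions agree on overlaps, since the surfaces have no automorphisms. So Lemma 3.5 applies, and $h$ is a chain homotopy between $1$ and $\sigma\pi$.

Finally, signed averaging over the symmetries of the cube commutes with $\partial$ and $\pi$. The map on alternating chains is therefore a direct summand of a surjective quasi-isomorphism. ∎

No datum in this proof has to be invariant under a symmetry.

### 3.4 Counting solutions

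For a cube $c$ of $\mathcal P$, let $Z(c)$ be the operator whose matrix entries count the solutions of virtual dimension zero. Closed inputs and outputs are exchanged by Poincaré duality, and thin cylinders contribute the identity or the Poincaré pairing. In (M), solutions are weighted by holonomy and topological energy. In (CY), they are weighted by $q^{f\cdot D}$.

**Theorem 3.7.** *The counts $Z$ define a field theory. Its closed state space is $H^*(X;\Lambda)$ with the Poincaré pairing, zero differential and $B=0$.*

*Proof.* **Energy.** The energy of a solution differs from its topological energy by the curvature integral of $K$, which is bounded on $c$. In (CY) this gives

$$0\le E(f)\le f\cdot D+C(c),\tag{3}$$

with $C(c)$ independent of $i$. Hence the exponents of $q$ are bounded below uniformly in $i$. For a fixed exponent and large $i$, Lemma 3.1 excludes all bubbles attached at the boundary.

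**Compactness.** Consider a limit of solutions of virtual dimension $v\le1$ and bounded energy. In (M), removing a bubble attached at the boundary lowers the dimension by at least two, so none occurs. Every nonconstant Floer strip has positive index. Condition (R2) excludes spheres attached to the domain, and genericity of the Floer data excludes spheres attached to strips.

For $v=0$ the solutions are therefore finite in number, and $Z(c)$ is defined over $\Lambda$. For $v=1$, gluing shows that the boundary points are of three kinds: a rigid strip breaks off; the parameter reaches a codimension one face of $c$; or a constraint reaches a face of its chain.

**Orientations.** Cap the ends with the orientation operators of the chords. This gives a Cauchy–Riemann operator on a compact bordered surface $\Sigma$, with spin boundary condition. The spin structure stably trivializes that boundary condition. After pinching off spheres, which contribute complex linear operators, we obtain $d$ copies of $\bar\partial$ on the trivial pair $(\mathbb C,\mathbb R)$.

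This operator has kernel $H^0(\Sigma;\mathbb R)$ and cokernel $H^1(\Sigma;\mathbb R)$. So the coefficient line of $\mathcal S$ orients the solution spaces. These identifications are compatible with gluing, by associativity of linear gluing [Se08, Section 11].

**The differential.** Count the boundary points for $v=1$.

- Strips at inputs and outputs give $[\partial,Z(c)]$.
- A strip at a broken open edge arises once from each side, and the two terms cancel.
- Faces of the constraining chains cancel, except for the boundary (2) of $P$. That boundary gives the two faces of a propagator coordinate.
- All other faces of $c$ contribute their own counts. For a neck of infinite length this is the gluing theorem.

Hence $[\partial,Z(c)]=Z(\partial c)$.

**Composition.** On a product of cubes, the solution space is a product of solution spaces, summed over the chords and cycles at the new edges. By (R1), both factors of a rigid solution are rigid. Since $\delta'$ represents the inverse of the Poincaré pairing, $Z$ respects composition and disjoint union.

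Rotating the disc at an input, an output or a broken edge changes neither the equation nor the constraints. A cube with such a rotation coordinate thus has no rigid solutions. This proves compatibility with thin cylinders, and gives $B=0$. Strips act by continuation maps, which are quasi-isomorphisms.

**Curvature.** In (M), the differential on $CF^*(L,L')$ squares to the difference of the disc potentials. These differences sum to zero around each boundary circle. So $Z$ takes values in complexes with scalar curvature, with morphisms only between equal curvatures. A complex with nonzero curvature is contractible, so this target is quasi-equivalent to ordinary complexes. This recovers the usual convention that objects with different potentials are orthogonal.

By Lemma 3.3 and Proposition 3.6, $\mathcal P$ is quasi-equivalent to $\mathcal S$. ∎

## 4 The comparison theorem

### 4.1 The open sector

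**Proposition 4.1.** *The open sector of $Z$ is the $A_\infty$ category defined by counting perturbed holomorphic polygons. The morphism of Theorem 2.1 is its cyclic open-closed map, and its Calabi–Yau structure is $\int_X\mathcal{OC}$.*

*Proof.* A consistent choice of strip-like ends decomposes each Stasheff polytope into regions indexed by trees. Each region is a product of truncated polytopes and intervals of neck lengths. Subdivide the truncated polytopes into cubes. A generic consistent choice of perturbation data then defines a map from the $A_\infty$ operad to $\mathcal P$, lifting the associative structure on homology. Its composite with $Z$ is the usual count of polygons.

A cyclic open-closed map [Ga23, GS25] is defined by counts over chains of discs with one interior output and at least one open input. There is one chain for each type of generator of the non-unital cyclic bicomplex, and its boundary is dictated by the differential. The morphism of Theorem 2.1 is also of this form, because $Z$ does not depend on the parametrized disc at the output.

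With that parametrization forgotten and the cyclic order of the inputs fixed, the space of such discs is contractible. The proofs of Lemma 3.3 and Proposition 3.6 show that its complex of regular chains has homology only in degree zero. By induction on degree, any two such systems of chains are homotopic, since both start with the class of a single disc with one input.

Finally, the cyclic trace of the open sector is given by the same discs without the interior point. Constraining that point to the fundamental cycle imposes no condition. So the trace is $\int_X\mathcal{OC}$. ∎

In (M) this category is $A$ by definition. In (CY) the relative Fukaya category is defined with a different class of perturbations, and we need the following.

**Lemma 4.2 (proved in Appendix B).** *In (CY), the data can be chosen so that the open sector of $Z$ is quasi-equivalent to $A\otimes_{\mathbb K}\Lambda$, compatibly with the cyclic open-closed maps.*

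### 4.2 The closed sector

**Proposition 4.3.** *The coefficient of $u_1^{-k_1}\cdots u_n^{-k_n}$ in $n!\,Z(\mathcal V_{g,n})$ is Poincaré dual to the multilinear form*

$$(\gamma_1,\dots,\gamma_n)\longmapsto\langle\tau_{k_1}\gamma_1,\dots,\tau_{k_n}\gamma_n\rangle^X_g .$$

*Proof.* **Step 1: string vertices in $\mathcal P$.** For a connected stable graph $G$, form a chain $\mathcal V_G$ in $\mathcal D$ as follows. Place a string vertex at each vertex. Give each edge a full twist, and the sum of the types neck and propagator. The boundary of this sum is broken minus sewn. Put

$$\mathcal V'=\sum_G\frac{\hbar^{g(G)}}{|\mathrm{Aut}\,G|}\,\mathcal V_G .$$

By (1), the sewn faces cancel the boundaries of the vertex chains. The remaining faces have one twisted broken edge. They cancel the terms $\hbar\Delta\mathcal V'$ and $\frac12\{\mathcal V',\mathcal V'\}$, according as the edge is nonseparating or separating.

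Thus $\mathcal V'$ solves (1) in $\mathcal D$, and it maps to $\mathcal V$ in $\mathcal S$. By Proposition 3.6 and induction on $2g-2+n$, it lifts to a solution $\mathcal V''$ in $\mathcal P$. The quantity to be computed is $Z(\mathcal V'')$. Let $v^k$ be the coefficient of $u^{-k}$ in $n!\,\mathcal V''_{g,n}$.

**Step 2: homology classes.** Treat every edge other than a finite neck as a node. A cube then maps to $\overline M_{g,n}$, and to the torus bundle $T\to\overline M_{g,n}$ of tangent directions at the markings. Twisting an edge that has become a node gives a degenerate cube.

Hence $n!\,\mathcal V'_{g,n}$ maps to an equivariant cycle on $T$, and only the terms in which all edges are necks survive. Its class lies in

$$H^{(S^1)^n}_{6g-6+2n}(T)=H_{6g-6+2n}(\overline M_{g,n}),$$

so it is a multiple of the fundamental class.

We compute the multiple near a maximally degenerate curve. Only the trivalent dual graph of that curve contributes there. Its vertex chains are points. The twist and length of each edge sweep out the plumbing disc once, and the weight $1/|\mathrm{Aut}\,G|$ is the orbifold weight. So the multiple is one. This is Costello's description of the fundamental class [Co09].

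The variable $u_j$ acts by cap product with $\psi_j$. Therefore the image of $v^k$ in $\overline M_{g,n}$ is a cycle representing

$$\psi_1^{k_1}\cdots\psi_n^{k_n}\cap[\overline M_{g,n}].\tag{4}$$

**Step 3: the count.** As in [RT97], choose a smooth projective variety $M'$ that is finite over $\overline M_{g,n}$ and étale over $M_{g,n}$ [Lo94]. Let $\overline{\mathcal D}$ be the complex of cubes of broken surfaces of type $(g,n)$, modified in two ways. We forget the parametrized discs except at necks, and we identify the family of stable curves with one pulled back from $M'$. Let $\overline{\mathcal P}$ be the corresponding complex with regular data.

These families have no automorphisms. So $\overline{\mathcal P}\to\overline{\mathcal D}$ is a quasi-isomorphism, by the proof of Proposition 3.6. The count $Z$ is defined on $\overline{\mathcal P}$, and it vanishes on boundaries because $V$ has zero differential. Consequently its value on a cycle depends only on the image of that cycle in $\overline{\mathcal D}$.

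A cube of $\mathcal P$ remembers an angle at each node. It thus maps to the real oriented blow-up of $\overline M_{g,n}$ along the boundary, over which the cover becomes unramified. Averaging over the lifts and then forgetting discs defines a chain map to $\overline{\mathcal P}$ that preserves $Z$.

By (1), every term of $\partial v^k$ has a rotation coordinate at an output or at a broken edge, and its datum is independent of that coordinate. Since $M'$ is finite over $\overline M_{g,n}$, the lifts are also independent of it. These terms become degenerate, so $v^k$ maps to a cycle in $\overline{\mathcal P}$.

We may therefore replace its data by any other regular data. Take a generic constant $J$ and a generic Hamiltonian one-form on the family of curves over $M'$, supported away from nodes and markings. By the transversality argument of Appendix A, these pull back to regular data on the finitely many cubes involved.

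The underlying cycle in $M'$ meets the boundary only at the centres of plumbing discs, in codimension two. So we are counting solutions of a single Ruan–Tian equation, with the markings constrained to cycles in $X$ and the domain constrained to a cycle representing (4). This is the definition of the Gromov–Witten invariant. ∎

### 4.3 The main theorem

**Theorem 4.4.** *In setting (M) or (CY), suppose that $A$ is homologically smooth and $\dim HH_*(A)=\dim H^*(X)$. Then $\mathcal{OC}$ is an isomorphism. For the resulting splitting and the Calabi–Yau structure $\int_X\mathcal{OC}$, it identifies the categorical enumerative invariants of $A$ with the Gromov–Witten invariants of $X$.*

*Proof.* All the assertions can be checked after extending scalars to $\Lambda$. By Theorem 3.7, Proposition 4.1 and Lemma 4.2, we may apply Theorem 2.1. It shows that

$$\mathcal{OC}:C_*(A)[d]\longrightarrow H^*(X;\Lambda)$$

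is a morphism of closed theories.

In particular, it carries the Mukai pairing to the Poincaré pairing. The Mukai pairing is nondegenerate because $A$ is smooth and proper [Shk13]. So $\mathcal{OC}$ is injective on Hochschild homology, and it is bijective by the hypothesis on dimensions.

The target has $B=0$. Thus the Hodge-to-de Rham spectral sequence of $A$ degenerates, and $\mathcal{OC}$ identifies $HC^-_*(A)[d]$ with $H^*(X;\Lambda)[[u]]$, compatibly with the pairings. The tautological splitting of the target corresponds to a splitting $s$ of $A$.

By (I1), the invariants of $(A,s)$ are those of the closed sector of $Z$. By (I2) they equal $Z(\mathcal V_{g,n})$. Proposition 4.3 completes the proof. ∎

## 5 Applications to mirror symmetry

### 5.1 The canonical splitting

Let $X\subset\mathbb P^{m-1}$ be the Fermat hypersurface of degree $m\ge5$, so that $d=m-2$. Every smooth hypersurface of this degree has the same Gromov–Witten invariants. Let $D$ be the union of the coordinate hyperplane sections, and let $Y$ be as in the introduction. We use two results.

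**Theorem 5.1.**

*(a) (Sheridan [Sh15].) There are finitely many Lagrangian spheres in $X\setminus D$, and a formal change of coordinate $z=z(q)$, such that the corresponding subcategory $A$ of the relative Fukaya category is Morita equivalent over $\mathbb C((q))$ to $D^b\mathrm{Coh}(Y)$.*

*(b) (Ganatra–Sheridan [GS25].) The cyclic open-closed map carries Getzler's Gauss–Manin connection to the quantum connection. Up to the sign convention for $u$, the latter is $\nabla=q\partial_q+u^{-1}D\star$.*

The canonical data of $Y$ are defined from Getzler's connection at $z=0$, as in [GPS15].

- The *canonical splitting* is the one given by the monodromy weight filtration.
- The *canonical volume form* $\Omega\in HH_d(Y)$ is flat for the induced connection on the associated graded. It is scaled so that its Yukawa coupling in the direction $z\partial_z$ has constant term $\int_XD^d$. This determines it up to sign.
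- A coordinate $q$ is *canonical* if the Kodaira–Spencer class of $q\partial_q$, applied to $\Omega$, is again flat on the associated graded. The passage from $z$ to such a coordinate is the *mirror map*.

The Calabi–Yau structure is the higher residue pairing with the lift of $\Omega$ by the splitting.

### 5.2 Mirror symmetry in all genera

**Theorem 5.2.** *The coordinate $q$ is canonical. There is an isometry*

$$HH_*(Y)[d]\cong H^*(X;\mathbb C((q)))$$

*that sends $\Omega$ to $1$. It identifies the categorical enumerative invariants of $Y$, for the canonical data, with the Gromov–Witten invariants of $X$, in every genus and with all insertions.*

*Proof.* The orbifold $Y$ is smooth and proper over $\mathbb C((q))$, so $A$ is smooth by Theorem 5.1(a). Its Hochschild homology has the dimension of the orbifold cohomology of $Y$. This is $\dim H^*(X)$, by mirror duality for Hodge numbers [BB96]. Hence Theorem 4.4 applies. By Morita invariance, it remains to check that its splitting and Calabi–Yau structure are the canonical ones.

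By Theorem 5.1(b) we can check this on quantum cohomology, as in [GPS15]. The residue of $\nabla$ at $q=0$ is $u^{-1}$ times cup product with $D$. By hard Lefschetz, its weight filtration is the filtration by the subspaces $H^{\geq j}(X)$. These subspaces are preserved by $D\star$, which raises degree by two. So they form the monodromy weight filtration, and the canonical splitting is the tautological one.

On the associated graded, the connection is $q\partial_q$. Thus $1$ is flat, and its Yukawa coupling has constant term $\int_XD^d$. So we may take $\Omega=\mathcal{OC}^{-1}(1)$, and the corresponding Calabi–Yau structure is $\int_X\mathcal{OC}$. Finally, $D\star1=D$ is also flat, so $q$ is canonical. ∎

**Corollary 5.3.** *Let $N_{g,e}$ be the genus $g$, degree $e$ Gromov–Witten invariant of the quintic threefold, and let $Y$ be the mirror quintic. For every $g\ge2$,*

$$\sum_{e\ge0}N_{g,e}\,q^{5e}=\frac1{2g-2}\,\langle\tau_1\Omega\rangle_g^{D^b\mathrm{Coh}(Y)} .$$

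*Proof.* A curve of degree $e$ has intersection number $5e$ with $D$. The Gromov–Witten class with the insertion $1$ is pulled back from $\overline M_g$, and $\psi_1$ pushes forward to $2g-2$. Now apply Theorem 5.2. ∎

By [CT24], the right-hand side is a finite sum over graphs, built from the $A_\infty$ operations of $Y$ and its canonical data.

## 6 Appendix A

### 6.1 Proof of Lemma 3.5

**Extension.** Near a face with a neck of infinite length, glue the given data. The results agree to infinite order at corners, because gluings at different edges commute. The forms $K$ lie in an affine space and the structures $J$ in a contractible space, so the data extend over the cube, as in [Se08, Section 9].

In (CY), use the same cutoff functions for every $i$. This keeps $K_i$ bounded. All further perturbations are small, are made over the interior of the cube, and decay to infinite order at its boundary.

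**Condition (R1).** Allow $K$ to vary on a nonempty open subset of each component of the domain. Consider the linearized universal equation, restricted to variations of $f$ that vanish at a given finite set of interior points.

An element $\xi$ of its cokernel solves the adjoint equation away from those points. Hamiltonian vector fields span every tangent space of $X$, so $\xi$ vanishes wherever $K$ may vary. By unique continuation $\xi=0$.

Hence the universal solution space is a manifold, and evaluation at distinct interior points is a submersion, even with the cube parameter fixed. This argument also applies to constant and multiply covered maps. By Sard–Smale, a generic $K$ makes the solution spaces transverse to any given countable collection of constraints. This proves (R1).

**Condition (R2).** First choose $J$ generically. Then simple spheres, and chains of distinct simple spheres meeting the constraining chains, are regular in the family [MS12, Chapter 6]. Where $J$ is prescribed to be $J_t$, this was arranged in the choice of Floer data. At the two ends of a propagator we perturb $J$ independently.

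We replace each tree of spheres by a constraint on $(b,f)$.

Suppose first that the tree is attached at an unmarked point $p$. In (M), deleting it lowers the virtual dimension by at least two. In (CY), deleting it leaves the dimension unchanged, but $f(p)$ must lie on a simple $J_{b,p}$-sphere. Simple spheres with one marked point have dimension $2d-4$ relative to $(b,p)$. So this is a condition of codimension four, while $p$ contributes two dimensions. The net loss is two.

Now suppose that the tree, of total Chern number $c$, lies at a marked point or a node. It joins a value of $f$ to a constraining chain, or it joins the two values of $f$ at the node. Pass to underlying simple spheres, and keep a shortest chain that makes this connection. It has $j$ distinct components and Chern number $c'\le c$, since all spheres have nonnegative Chern number.

If $j\geq1$, the chain replaces the original constraint by one whose dimension is larger by $2c'-2j$. The index of $f$ is smaller by $2c$. The net loss is

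$$2(c-c')+2j\ge2 .$$

If $j=0$, then $f$ satisfies the original constraint, and the preceding case applies with $p$ fixed.

There are countably many constraints of these kinds, and they do not depend on $K$. Different trees constrain $f$ at different points, so it does not matter whether they share a sphere. A generic $K$ is transverse to all of them, by the argument for (R1). This proves (R2). ∎

## 7 Appendix B

### 7.1 Proof of Lemma 4.2

Call a datum *adapted* if $K$ vanishes near $D$ and every component of $D$ is $J$-holomorphic. Solutions for adapted data meet $D$ positively.

In [Sh15, PS23, GS25], the intersections of a disc with the divisor are marked, and the adapted data are allowed to depend on these *stabilizing points*. Each disc is weighted by $q^{f\cdot D}$ and divided by the number of orderings of the points. If an auxiliary system of ample divisors is used for stabilization, the argument below applies with data adapted to that system as well.

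We use Floer data for which $CF^*(L,L)$ has generators only in degrees $0$ and $d$. Since $d\geq3$, the curvature terms vanish.

**Step 1: adapted data without stabilizing points.** The regular data on discs in Proposition 4.1 can be chosen adapted. The structures $J_{L,i}$ are adapted by the last assertion of Lemma 3.1. No disc lies in $D$, so the proof of (R1) is unchanged.

For (R2), consider a simple sphere whose smallest containing stratum is $D_I$. For generic adapted $J$ it is regular as a curve in $D_I$. The components of $D$ are ample, so by adjunction its moduli space has dimension at least $4|I|$ less than was used in Appendix A. The incidence with the next sphere of a chain, imposed inside a common stratum, loses at most $2|I|$ in codimension. Take the cycles $N_a$ transverse to the strata. The estimates of Appendix A then still hold.

Generically, rigid discs also meet $D$ transversely. We call these the *plain* data. A bubble in a limit of discs with $f\cdot D<i$ has area less than $i$, by positivity of intersections.

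**Step 2: discs without inputs.** Fix $i$. Consider discs labelled $L$ with one open output, no inputs, and between $1$ and $i-1$ stabilizing points. Choose consistent adapted data on them, including the Floer datum of $(L,L)$, that tend to $(0,J_{L,i})$ as $\varepsilon\to0$. For $\tau\in[0,1]$, also consider the data obtained by scaling their difference from $(0,J_{L,i})$ by $\tau$.

If $\varepsilon$ is small, none of these equations has a solution whose intersections with $D$ are the stabilizing points, even allowing breaking and bubbling. Otherwise, let $\varepsilon\to0$. Gromov compactness gives a $J_{L,i}$-holomorphic disc on $L$, with trees of spheres attached, that meets $D$ and has area less than $i$. Either the disc is nonconstant, or a nonconstant sphere meets $L$. Both contradict Lemma 3.1.

We fix such an $\varepsilon=\varepsilon_i$, and use it for the plain data.

**Step 3: comparison of counts.** Consider the finitely many families of discs with at most $i$ inputs and fewer than $i$ stabilizing points that define the $A_\infty$ operations and $\mathcal{OC}$ modulo $u^i$. Pull back the plain data by forgetting the stabilizing points.

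The result is consistent on every boundary stratum, except those containing a tree of discs with neither inputs nor the interior output. On such a tree the pullback is $(0,J_{L,i})$, whereas consistency requires the data of Step 2.

In a neighbourhood $U$ of these strata, interpolate between the two by letting $\tau$ increase from $0$ to $1$ as the neck grows. If $U$ is small enough, there are no solutions over $U$ for the original or the interpolated data. Indeed, a sequence of solutions approaching the strata would produce a configuration excluded in Step 2. We choose $U$ by induction on the numbers of inputs and stabilizing points, so that the choices agree on faces.

Outside $U$, the rigid solutions are the plain ones with their intersections ordered. They are regular, and the compactified zero-dimensional spaces contain nothing else. So a final small perturbation, making the data generic in the sense of the relative Fukaya category, does not change these finitely many counts.

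Extend the data to all remaining families. We obtain a relative Fukaya category $A_i$ over $\mathbb C[[q]]$ with a cyclic open-closed map. Its structure constants with at most $i$ inputs agree with the $i$-th plain counts modulo $q^i$ and $u^i$.

**Step 4: the limit.** Let $A_0$ be the category over $\mathbb C[[q]]$ defined by one fixed choice of data, so that $A=A_0[q^{-1}]$. Following [Se08, Section 10], form a relative Fukaya category with two copies $L,L'$ of each object. Choose its data so that the two full subcategories are $A_0$ and $A_i$. Extend the data for $\mathcal{OC}$ in the same way.

The ranks of the morphism spaces are independent of $i$. Taking the class in $\widehat{\mathbb C}$ of each sequence of structure constants gives an $A_\infty$ category over $\widehat{\mathbb C}[[q]]$ with a cyclic open-closed map. One full subcategory is the scalar extension of $A_0$. By Step 3, the other becomes the open sector of $Z$ after inverting $q$.

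Modulo $q$, the objects $L$ and $L'$ are the same exact Lagrangian, so they are isomorphic. The obstructions to lifting an isomorphism order by order in $q$ lie in $H^1(S^d;\widehat{\mathbb C})=0$. The lift is again an isomorphism, by completeness. Both inclusions are therefore quasi-equivalences, and both commute with $\mathcal{OC}$. ∎
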